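\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}[1]{\langle #1\rangle}

\begin{document}

\title[Universality of the Airy process]
{On the universality of the Airy process in directed last-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider last-passage percolation on the square lattice with independent weights that have a log-concave density with an exponential tail, for example a Gamma density of shape at least one. We prove that in every direction the rescaled last-passage time converges to the Airy process. In particular the fluctuations have exponent $1/3$ and the Tracy-Widom law.
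\end{abstract}

\maketitle

\section{Introduction and results}

Let $w(i,j)$, $(i,j)\in\mathbb Z^2$, be independent positive random variables with a common density $\varphi$, and put
\begin{equation}
G(m,n)=\max_\pi\sum_{(i,j)\in\pi}w(i,j),
\end{equation}
with $\pi$ ranging over the up/right paths from $(1,1)$ to $(m,n)$. Under a moment condition $G([\xi n],n)/n$ converges to a concave function $\Gamma(\xi)$, \cite{Ma}.

For exponential and geometric weights Johansson, \cite{Jo1}, proved that
\begin{equation}\label{TW}
\PP\Big[\frac{G([\xi n],n)-n\Gamma(\xi)}{c(\xi)n^{1/3}}\le s\Big]\to F_{\rm TW}(s),
\end{equation}
the Tracy-Widom GUE distribution. When the endpoint varies on the scale $n^{2/3}$ one obtains $\mathcal A(y)-y^2$, where $\mathcal A$ is the Airy process, \cite{PS}, \cite{Jo2}. The full scaling limit is the directed landscape, \cite{DOV}, \cite{DV}. In \cite{Jo3} Johansson tested the robustness of this limit inside the solvable family. With exponential weights of rate $i^\alpha+j^\alpha$ he found the extended Airy kernel for $\alpha\le1/3$, and limits that depend on the rates for $\alpha>1/3$.

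The Airy process is called universal because of the conjecture that the law of the weights does not matter either. For non-solvable weights (\ref{TW}) has been established only close to an axis, \cite{BS}, \cite{BM}, where the model can be compared with Brownian last-passage percolation. In a fixed direction, stationary versions of the model were constructed in \cite{MP}, \cite{GRS}, and the differentiability of $\Gamma$ was proved recently in \cite{JRS}. We know of no result in the literature that gives the limit law, or even the exponent $1/3$, for a non-solvable weight distribution in a fixed direction.

In this paper we prove the conjecture under the assumption
\begin{equation}\label{A}
\log\varphi\text{ is concave on }(0,\infty),\qquad(\log\varphi)'\ge-\kappa_0\text{ for some }\kappa_0<\infty.
\end{equation}
This holds for all Gamma densities of shape at least one, and for all finite sums of independent exponential variables. No closeness to a solvable model is assumed.

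We first explain heuristically why the result should be true. Consider a solution of
\begin{equation}\label{rec}
h(k,j)=\max(h(k-1,j),h(k,j-1))+w(k,j)
\end{equation}
with stationary increments. For exponential weights $h$ is a random walk along each row, and in general nothing explicit is known about it. Insert half of a new column into the lattice, and move its tip around. Passage times to $(x,n)$ and to $(x',n)$ feel the tip in the same way where their maximizing paths coincide. Where the paths are apart, only one of them feels it. This leads to an identity of the form
\begin{equation}\label{heur}
\E[(h(x+1,n)-h(x,n)-\rho)\Psi]\approx\sum_{x'}\text{sgn}(x'-x)\,\E\Big[\mathfrak s_{xx'}\frac{\partial\Psi}{\partial h(x',n)}\Big],
\end{equation}
where $\rho$ is the mean increment and $\mathfrak s_{xx'}\ge0$ is determined near the single point where the two paths branch. If $\mathfrak s$ is of order one, the increments are diffusive. If moreover the surroundings of the branch point forget the large scales, then $\mathfrak s$ can be replaced by a constant, and (\ref{heur}) becomes Stein's equation for Brownian motion. A local evolution that preserves Brownian motion should in turn be the one that produces the Airy process. We obtain the following results.

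\begin{theorem}\label{thm1}
Assume (\ref{A}). Then $\Gamma$ is differentiable and strictly concave on $(0,\infty)$. For every $\xi>0$ there are sequences $a_n$ and $b_n\asymp a_n^2$, regularly varying with indices $1/3$ and $2/3$, such that
\begin{equation}
\frac{G([\xi n+b_ny],n)-n\Gamma(\xi)-\Gamma'(\xi)b_ny}{a_n}\to\mathcal A(y)-y^2
\end{equation}
in distribution, uniformly for $y$ in compact sets. In particular, the variable $(G([\xi n],n)-n\Gamma(\xi))/a_n$ converges to $F_{\rm TW}$, together with all its moments, and $\text{\rm Var\,}G([\xi n],n)=n^{2/3+o(1)}$.
\end{theorem}

\begin{theorem}\label{thm2}
Assume (\ref{A}) and let $\rho>\E w$. There is a solution of (\ref{rec}) with stationary increments for which $B(k)=h(k,0)-h(0,0)-\rho k$ has mean zero and variance $V(k)\asymp|k|$. The process $B([dy])/\sqrt{V(d)}$ converges to standard Brownian motion as $d\to\infty$, locally uniformly in $\rho$.
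\end{theorem}

\begin{remark}\rm
We do not prove that the slowly varying factor $a_n/n^{1/3}$ has a limit, as it does in (\ref{TW}). Bounded weights and Gaussian tails are excluded by (\ref{A}). Facts about solvable models are used only in section \ref{s8}, to identify the limit.
\end{remark}

Several of our tools come from earlier work. Comparison with stationary solutions is taken from \cite{BCS}, \cite{CP}, the variance decomposition in lemma \ref{doub} from \cite{NP}, barriers from \cite{BSS}, and the counting of disjoint geodesics from \cite{BHS}. Stein's method was applied to the KPZ equation in \cite{GQ}. The loss of memory at a branch point is an analogue of Kesten's construction of the incipient infinite cluster, \cite{Ke}. Lemma \ref{burke} is a relative of Rains' identity, \cite{Ra}, and the exchange of thin time slabs also appears in \cite{DZ}.

Sections \ref{s2} and \ref{s3} show that the increments are diffusive, and sections \ref{s4} and \ref{s5} deduce estimates on the natural scale. Sections \ref{s6} and \ref{s7} treat the branch point and prove theorem \ref{thm2}. Theorem \ref{thm1} is proved in section \ref{s8}.

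\section{Proofs}

\subsection{Notation}

The weight $W(\pi)$ of a path is the sum of $w$ over its sites except the first. Let $L(u,v)$ be the largest weight of a path from $u$ to $v$ whose first step is up. Maximizers are a.s. unique and are called geodesics. Passage times across disjoint slabs of rows are independent. If $u\le u'$ lie on one row and $v\le v'$ on a higher row, then
\begin{equation}\label{cross}
L(u,v')+L(u',v)\le L(u,v)+L(u',v').
\end{equation}
The solutions of (\ref{rec}) that we use are given by $h(v)=\max_u[h(u)+L(u,v)]$, with $u$ on any lower row. Their geodesics form a forest. Reflection in the origin gives backward solutions, and $L(\cdot,v)$ is one of them, up to a shift by one row.

We use four standard facts.
\begin{itemize}
\item[(H)] Decreasing events are positively correlated (Harris).
\item[(BK)] The largest total weight of disjoint paths, one from each of some given families, is stochastically smaller than if each family had its own independent weights, \cite{BK}.
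\item[(P)] If $X$ is a convex function of the weights and $\mathcal C$ a convex event, then $\PP[\mathcal C,X\le a]$ is log-concave in $a$, \cite{Pr}.
\item[(F)] Raising a weight by $u$ lowers its density by at most a factor $e^{\kappa_0u}$.
\end{itemize}
Constants are uniform for $\rho$ in compact subsets of $(\E w,\infty)$. We write $\OO(a)$ for a random variable whose $L^p$-norm is at most $C_pa$ for every $p$. An event holds with overwhelming probability (w.o.p.) in $t$ if it fails with probability $O(t^{-p})$ for every $p$. We omit integer parts, and the bounded errors that they cause in the centering.

\subsection{An upper bound for the increments}\label{s2}

The \emph{flat} solution is the one with $h(k,0)=\rho k$. On a given row $n$ we write $B(k)=h(k,n)-h(0,n)-\rho k$.

\begin{lemma}\label{upper}
The following holds for the flat solution, uniformly in $n$.

a) $\PP[|B(d)|\ge u]\le Ce^{-cu^2/(d+u)}$.

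b) Given $\eps,p$ there is a $K$ such that, for large $N$, with probability at least $1-2^{-pN}$ all but $\eps N$ of the integers $0\le i\le N$ satisfy
\begin{equation}\label{temp}
|B(k)|\le K2^{i/2}(1+2^{-i}|k|)^{2/3}\quad\text{for all }k.
\end{equation}
\end{lemma}

\begin{proof}
Think of $h(k,j)$ as the time when customer $k$ leaves server $j$. We realize the service times in a different way. By (\ref{A}) the hazard rate of $w$ is nondecreasing and bounded, so it equals $\nu[0,u]$ for a finite measure $\nu$. In each row take an independent Poisson process of intervals $[t-l,t]$, called sticks, with intensity $dt\,\nu(dl)$. The service at $z=(k,j)$ starts at $s_z=\max(h(k-1,j),h(k,j-1))$. It ends at the first right end of a stick in row $j$ whose left end is $>s_z$. The service times are then independent with density $\varphi$. Let the arrival times be $\rho k+U$, with $U$ uniform on $[0,\rho]$.

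Let $N(x)$ count the departures from row $n$ up to time $x$, and put $X(J)=N(J)-|J|/\rho$ for an interval $J$. We claim that if $\Psi=\exp\sum\lambda_iX(J_i)$ and $|\lambda|=\sum|\lambda_i|\le4$, then
\begin{equation}\label{stick}
|\E[X(J)\Psi]|\le C|J||\lambda|\,\E\Psi.
\end{equation}
We use only the customers $|k|\le k_0$ and let $k_0\to\infty$ at the end. This is allowed because $N(J)$ is bounded by a Poisson variable.

Put $F=N(x)$. For given stick lengths, $F$ and $\Psi$ are piecewise constant functions of $x$, $U$ and the finitely many relevant positions $t_q$, with polyhedral walls. On a wall define $\Psi$ as the mean of its two values. Since $F$ is invariant under a common shift of all the variables,
$$\Psi\,\partial_xF=-\Psi\,\partial_UF-\sum_q\Psi\,\partial_{t_q}F$$
as measures. Integrate over $x\in J$ and take expectations. The left side gives $\E[N(J)\Psi]$. As $U$ goes from $0$ to $\rho$, each $N(y)$ drops by at most one, and $F$ drops with probability tending to one. So the first term on the right gives $|J|\rho^{-1}(1+O(|\lambda|))\E\Psi$. By Mecke's formula the second gives
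$$-\int_Jdx\sum_j\int\nu(dl)\,\E\int\Psi\,d_tF,$$
where one extra stick $[t-l,t]$ slides along row $j$.

The extra stick matters only when it lies inside a service interval $(s_z,h(z))$, and then it forces $h(z)=t$. After such a forcing no customer leaves earlier than its predecessor did before. Hence $N(y)$ increases by one when $t$ is below a threshold $d_y(z)\ge s_z$, and is unchanged when $t$ is above it. Write $\Psi(t)$ for the forced value. The contribution of $z$ to $\int\Psi\,d_tF$ is zero if $d_x(z)<s_z+l$, and otherwise it is
$$\tfrac12[\Psi(h(z))-\Psi(d_x+)]+\tfrac12[\Psi(s_z+l)-\Psi(d_x-)].$$
Call $z$ \emph{active} for $y$ if $d_x(z)$ and $d_y(z)$ are distinct and both exceed $s_z$. The contribution is at most $C\Psi$ times the sum of those $|\lambda_i|$ for which $z$ is active for an endpoint of $J_i$. So (\ref{stick}) follows if, given all departure times, the expected number of active sites is bounded.

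Let $S_z$ be the event that the stick of row $j$ with the largest left end $\le s_z$ also has its right end $\le s_z$. Suppose that $z$ and $z'$ are active. Consider the first customer to leave row $n$ after time $x$. Every chain of successive services that keeps this customer beyond time $x$ contains both $z$ and $z'$, so we may assume that $z'$ precedes $z$. On $S_z$, a forcing at $z'$ either leaves $h(z)$ unchanged or makes it $\le s_z$. In the first case neither $N(x)$ nor $N(y)$ increases, and in the second both do. Thus $d_x(z')=d_y(z')$, a contradiction. So $S_z$ holds for at most one active site.

Whether $z$ is active is determined by the departure times, the higher rows, and the sticks of row $j$ with left end $>s_z$. Condition on these. Each earlier service interval in row $j$ is ended by a stick whose length has law $\nu$ conditioned to fit, and the sticks not contained in a service interval are still Poisson. Choose $l_0$ with $\nu[0,l_0]\ge|\nu|/2$. The interval $(s_z-l_0-1,s_z]$ is idle or contains a departure. In both cases some stick lies in $[s_z-2l_0-1,s_z]$ with probability $\ge c$. Independently, with probability $\ge c$ no stick starts there and ends after $s_z$. Hence $S_z$ has conditional probability $\ge c^2$, and (\ref{stick}) is proved.

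From (\ref{stick}), $\E e^{\lambda X(J)}\le e^{C\lambda^2|J|}$. If $|J_i|=2^i$ we switch on $\lambda_i=\pm2^{-i/2}$ in the order of decreasing $i$, and obtain $\E\exp\sum_{i\le N}\pm2^{-i/2}X(J_i)\le C^N$. Let $M_{i,l}$ be the maximum of $2^{-i/2}|X(J)|$ over the dyadic $J\subset[-2^{i+l},2^{i+l}]$ of length $2^i$. Then $\E\exp\sum_{i\le N}M_{i,l}\le(C2^l)^{N+1}$. For $\Sigma_i=1+\sum_{l\le i}2^{-l/2}M_{i-l,l}$, H\"older's inequality gives $\E\exp(c\sum_{i\le N}\Sigma_i)\le C^N$, and $|X(J)|\le C2^{i/2}\Sigma_i$ for all $J\subset[-2^i,2^i]$. By the maximal inequality, outside an event of probability $2^{-3pN}$, all but $\eps N/2$ of the $i\le N$ have $\Sigma_{i'}\le K(1+i'-i)$ for every $i'\ge i$.

The increments of $h(\cdot,n)$ have the Palm law of the departure process. By the Cauchy-Schwarz inequality, passing to this law costs at most a square root in the exceptional probabilities. Since $|B(k)|=\rho|X(J)|$ for the interval $J$ between $h(0,n)$ and $h(k,n)$, both statements follow.
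\end{proof}

The increments along row $j$ form a Markov chain in $j$. By a) the laws are tight, and one step of the chain is, up to a small probability, a continuous local map. A Ces\`aro limit therefore gives a \emph{stationary} solution with slope $\rho$, which also satisfies lemma \ref{upper}. Its increments on a row are independent of the weights above. Finitely many slopes can be constructed together, with horizontal increments increasing in $\rho$. By the shape theorem, as in \cite{MP}, \cite{GRS}, the mean vertical increment is
\begin{equation}\label{leg}
H(\rho)=\sup_{\xi\ge0}(\Gamma(\xi)-\rho\xi).
\end{equation}
By \cite{Ma}, $\Gamma(\xi)-\E w\sim2\sqrt{\xi\,\text{Var}\,w}$ as $\xi\to0$, and $\Gamma(\xi)=\xi\Gamma(1/\xi)$. So (\ref{leg}) matches the directions $0<\xi<\infty$ with the slopes $\rho>\E w$.

\subsection{The basic identity}\label{s3}

For a profile $f$ let $c(f)$ be the curve which, for $k$ decreasing from $\infty$ to $-\infty$, moves coordinate $k$ from $f(k)$ to $f(k+1)-\rho$. Let $h$ be the flat solution and $z=(k,j)$, $1\le j\le n$. Define a profile $\phi=\Phi_z(X_1,X_2)$ on row $j$ by $\phi(i)=h(i,j)$ for $i<k$, $\phi(k)=X_1$, and
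$$\phi(i)=\max(\phi(i-1),h(i+1,j-1)-\rho)+w(i+1,j),\qquad i>k,$$
where this recursion is started with $X_2$ in place of $\phi(k)$. Put
$$\iota=h(k+1,j)-h(k,j)-\rho,$$
and let $T_z$ be the triangle with vertices $(0,0)$, $(0,\iota)$, $(\iota,\iota)$. For $s\in T_z$ let $h^{z,s}$ be the profile on row $n$ that evolves from $\Phi_z(h(z)+s_1,h(z)+s_2)$. Each $h^{z,s}(x)$ has the form $\max(s_1+\alpha_1,s_2+\alpha_2,\alpha_3)$. For $x<x'$ define a positive measure by
$$\QQ_{xx'}[\psi]=\sum_z\E\int_{T_z}1\{\partial_{s_1}h^{z,s}(x)=\partial_{s_2}h^{z,s}(x')=1\}\,\psi(h^{z,s})\,ds.$$
The indicator says that the maximizer to $x$ goes up from $z$, and the maximizer to $x'$ goes right from $z$.

\begin{lemma}\label{ident}
If $\Psi$ is a smooth function of finitely many coordinates, bounded together with its gradient, then
$$\E\int_{c(h(\cdot,n))}\Psi(f)\,df(x)=\sum_{x'>x}\QQ_{xx'}[\partial_{x'}\Psi]-\sum_{x'<x}\QQ_{x'x}[\partial_{x'}\Psi].$$
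\end{lemma}

\begin{proof}
Pull the form $\Psi\,df(x)$ back to row $j$ by the evolution, and let $I_j$ be its expected integral over $c(h(\cdot,j))$. Then $I_0=0$. To compute $I_j-I_{j-1}$, write $\Phi_k=\Phi_{(k,j)}$, $p_k=h(k,j)$ and $q_k=h(k+1,j)-\rho$. Consider the images under $\Phi_k$ of the three segments
$$\mathsf v_k:(p_k,p_k)\to(p_k,q_k),\quad\mathsf h_k:(p_k,q_k)\to(q_k,q_k),\quad\mathsf d_k:(p_k,p_k)\to(q_k,q_k).$$
The segment $\mathsf h_k$ is the $k$th piece of $c(h(\cdot,j))$. The segment $\mathsf v_{k-1}$ is the curve $\Phi_k(X,X)$ with $X$ going from
$$r_k=\max(h(k-1,j),h(k+1,j-1)-\rho)+w(k+1,j)$$
to $q_k$. Hence $\mathsf d_k-\mathsf v_{k-1}$ is $\Phi_k(X,X)$ with $X$ going from $p_k$ to $r_k$. The map $\Phi_k$ involves neither $w(k,j)$ nor $w(k+1,j)$. The expected integral is therefore unchanged if we replace $w(k+1,j)$ by $w(k,j)$ in $r_k$. The resulting curve is the image of the $k$th piece of $c(h(\cdot,j-1))$ under the row of weights $\dots,w(k,j),w(k+2,j),\dots$, which has the law of row $j$.

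So $I_j-I_{j-1}$ is the sum over $k$ of the expected integrals over $\mathsf v_k+\mathsf h_k-\mathsf d_k$. The rearrangement is justified because the terms vanish for $k>x$ and, since $\rho>\E w$, decay exponentially as $k\to-\infty$. Each loop is the clockwise boundary of a triangle, whatever the sign of $\iota$, and we apply Stokes' theorem. By (\ref{cross}), it happens only on a null set that a coordinate depends on $s_2$ while a coordinate to its right depends on $s_1$.
\end{proof}

Taking $\Psi=\Theta'(B(d))$ and $x=0$, we obtain by monotone approximation, for smooth convex $\Theta$,
\begin{equation}\label{convex}
\E\Theta(B(d+1))-\E\Theta(B(d))=\QQ_{0d}[\Theta''(B(d))].
\end{equation}

For $x<x'$ put $g(u)=L(u,(x,n))$, $g'(u)=L(u,(x',n))$ and $D=g'-g$. By (\ref{cross}), $D$ is nondecreasing along rows. At the sites where a geodesic to $x$ leaves successive rows, $D$ is nonincreasing, and for a geodesic to $x'$ it is nondecreasing. The \emph{loss} of a path from $u$ on row $0$ to $(x,n)$ is $h(x,n)-h(u)-W(\pi)$. Call a row \emph{$b$-split} if a path to $x$ and a path to $x'$, both with loss at most $b$, leave it at sites $u,u'$ with $D(u)<D(u')$. All rows above a $b$-split row are $b$-split. If the geodesics from $u$ to $x$ and from $u'$ to $x'$ meet, then $D(u)\ge D(u')$.

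\begin{lemma}\label{lower}
For the stationary solution and every $b$, $\E(\pm B(d)-b\sqrt d)^+\ge c(b)\sqrt d$ for large $d$.
\end{lemma}

\begin{proof}
We first show that the flat geodesics to $(0,n)$ and $(1,n)$ merge with probability tending to one. Otherwise, for arbitrarily large $n$, the sites where geodesics to row $n$ leave row $j$ have density $\ge\delta$ for every $j$. For large $b$, with probability $\ge\delta/4$ a given $u$ is such a site and the next one, $u'$, has $h(u')-h(u)\le b$. These two sites lead to adjacent endpoints $x,x+1$. Raise $w(u)$ by $2b+1$. Then row $j$ is $b$-split for this pair. Row $j-1$ is not, since all paths with loss $\le b$ contain $u$. By (F) and translation invariance, each row is the lowest $b$-split row for the pair $0,1$ with probability $\ge c$. This is impossible for large $n$.

Now let $x=0$, $x'=d$, and suppose that the geodesics merge. Let $l(z)$ be the least loss of a path through $z$ to $x$. Along the geodesic to $x'$, $l$ increases from $0$ to $\infty$. It increases only at steps to the right, and then by the margin $m(z)$ with which paths from $z$ to $x$ prefer to go up. Hence $\sum\min(m(z),1)\ge1$, where the sum is over the sites of this geodesic with $l(z)\le1$.

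Compare $\Phi_z(h(z)+s_1,h(z)+s_2)$ with $h(\cdot+1,j)-\rho$, which has the law of the flat profile. Paths that go up from position $k$ are lowered by $v_1=\iota-s_1$, and those that go right by $v_2=\iota-s_2$. Paths that pass on the left are raised by at most $\rho$, and the others are unchanged. Take a site as in the previous paragraph, for this shifted solution, and raise its weight by $\rho+3$. Then $\iota\ge1$, and the indicator in $\QQ$ equals one whenever $0\le v_2\le v_1\le1$ and $v_1-v_2<m(z)$. This set has area $\ge\min(m(z),1)/2$, and on it $B(d)$ has changed by at most $2$. By (F),
$$\QQ_{0d}[e^{\lambda B(d)}]\ge c\,\E[e^{\lambda B(d)};\text{ the geodesics merge}].$$
Insert this in (\ref{convex}) and let $n\to\infty$. For the stationary solution and small $|\lambda|$ we get $\E e^{\lambda B(d)}\ge(1+c\lambda^2)^{d-1}$. The claim follows from lemma \ref{upper}a and the Paley-Zygmund inequality, with $\lambda$ a large multiple of $\pm d^{-1/2}$.
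\end{proof}

\subsection{The limit shape}\label{s4}

Let $\mu=H''$, a positive measure, and $I_\theta=[\rho-\theta,\rho+\theta]$. Fix a subgradient $-\xi$ of $H$ at $\rho$, and write $\pt{y,j}=(y+\xi j,j)$. The lines of constant $y$ are the characteristics. A bar on $h$, $W$ or $L$ means that we subtract $\rho$ for each step to the right and $H(\rho)$ for each step up. Put
$$\bar L_t(y,y')=\bar L(\pt{y,0},\pt{y',t}),\qquad\bar H(\theta)=H(\rho+\theta)-H(\rho)+\xi\theta.$$
From now on the weight of a path means $\bar W$. For the stationary solution let $Y=\bar h\pt{0,t}-\bar h\pt{0,0}$, and let $\pt{Z,0}$ be the start of the geodesic to $\pt{0,t}$.

\begin{lemma}\label{exit}
If $\theta$ is small and $t\mu(I_\theta)\le\theta^{-2}$, then $Y=\OO(\theta^{-1})$, $Z=\OO(\theta^{-2})$ and $\max_y(\bar L_t(y,0)+\theta|y|/4)=\OO(\theta^{-1})$.
\end{lemma}

\begin{proof}
Let $M=\max_{|y|\le R}\bar L_t(y,0)$ and $q(a)=\PP[M\ge a]$. Outside an event of probability $e=2\PP[|Z|>R]+Ce^{-cs}$, the geodesics to $\pt{0,t}$ and $\pt{3R,t}$ start at different sites, and so are disjoint, and their weights, $M$ and $Y$ are within $s\sqrt R$ of each other. By (BK), $q(a+s\sqrt R)\le q(a)^2+e$. Iterating $s$ times on each side of the median, we see that $Y$ is within $Cs^2\sqrt R$ of its median except with probability $Ce$. With $R=Au$ this gives
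$$\PP[|Y-\text{med}\,Y|>u]\le Ce^{-c(u/A)^{1/4}}+C\,\PP[|Z|>Au].$$
Since $\E Y=0$, optimizing in $A$ gives $\|Y\|_p\le C(1+\|Z\|_p)^{1/2}$.

The same holds for the variables $Y_\alpha$, $Z_\alpha$ of slope $\rho+\alpha$, centered with that slope but defined with the same $\xi$. Let $|\alpha|+\beta\le\theta$. Passage times are bounded by increments of the solutions with slopes $\rho+\alpha\pm\beta$, and $t|\bar H(\alpha\pm\beta)-\bar H(\alpha)|\le\beta^{-1}$. In the centering of slope $\rho+\alpha$, lemma \ref{upper}a thus gives
\begin{align*}
\max_y(\bar L_t(y,0)+\beta|y|/2)&\le|Y_{\alpha+\beta}|+|Y_{\alpha-\beta}|+\OO(\beta^{-1}),\\
\bar L_t(Z_\alpha,0)&\ge Y_\alpha-\beta|Z_\alpha|/4-\OO(\beta^{-1}).
\end{align*}
Hence $\|Z_\alpha\|_p\le\frac18\sup_{|\alpha'-\alpha|\le\beta}\|Z_{\alpha'}\|_p+C\beta^{-2}$. These norms are bounded for fixed $t$. Taking $\beta=(\theta-|\alpha|)/2$ we obtain $\sup_\alpha(\theta-|\alpha|)^2\|Z_\alpha\|_p\le C$, and the lemma follows.
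\end{proof}

\begin{lemma}\label{doub}
For small $\theta$, $\mu(I_{3\theta/2})\le C\mu(I_\theta)$.
\end{lemma}

\begin{proof}
Measure $y$ in units of $\theta^{-2}$ and weights in units of $\theta^{-1}$. Let $T\mu(I_\theta)\le\theta^{-2}$, so that lemma \ref{exit} applies to all $t\le T$. The function $M_t(y')=\max_y\bar L_t(y,y')$ is the centered flat solution. Both $M_t(0)$ and its maximizer $y^*$ are $\OO(1)$. Put $e(t)=-\E M_t(0)$. We have $0=\E Y=\E\max_y(B(y)+\bar L_t(y,0))$, with $B$ centered and independent of $\bar L_t$. Comparing $y^*$ with one other point, lemma \ref{lower} gives
\begin{equation}\label{jensen}
e(t)\ge c(b)\,\PP[\bar L_t(y,0)\ge M_t(0)-b\text{ for some }y\text{ with }|y-y^*|\ge1].
\end{equation}
If $e(t)\ge\delta$, then $\PP[M_t(0)\le-\delta/2]\ge c(\delta)$. Lemma \ref{upper}a on short intervals and (H) then give
\begin{equation}\label{low}
\PP[M_t\le-\delta/4\text{ on }[-R,R]]\ge c(\delta,R).
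\end{equation}

We first show that $e(t)\ge\delta$ implies $T/t\le C(\delta)$. Split the rows up to $T$ into blocks of $m$ slabs of height $t$, and put $R=\sqrt m$. For one block let $\mathcal B$ be the event that (\ref{low}) occurs in each slab. By (H), the weights conditioned on $\mathcal B$ can be coupled below the original ones. If $m$ is large, the original weights have the following two properties with probability $\ge1/2$. By lemma \ref{exit}, a path to $\pt{0,T}$ that is outside $[-R,R]$ on one of the $m+1$ dividing rows falls short of the stationary solution by at least $1$. By lemma \ref{upper}a and lemma \ref{exit}, $\bar h$ varies by at most $m\delta/8$ over $[-R,R]$ on the first and last of these rows together. In that case the lowered weights give a value at $\pt{0,T}$ that is smaller by at least $1$. So conditioning on $\mathcal B$ lowers the mean of this value by $1/2$. The blocks are independent, so its variance is at least $cT/t$. It is also bounded, by lemma \ref{exit}.

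Next we show that $t\bar H(\pm2\theta)\le C$ if $e(t)$ is small enough. Let $X$ be the largest weight of a path within the rows $[0,t]$ from the band $|y-R|\le1$ to the band $|y|\le1$. Continue such a path from the first row in which one of a given weight has been completed. By lemma \ref{exit}, with conditional probability $\ge1/2$ it reaches row $t$ with bounded displacement and bounded cost. Do the same downwards. This gives
$$\PP[X\ge a]\le4\,\PP[\bar L_t(y,y')\ge a-C\text{ for some }|y-R|,|y'|\le C].$$
Comparison with $\bar h$ shows that $X^+=\OO(\sqrt R)$, and the same holds for paths with arbitrary endpoints in $|y|\le2R$. If $y$ is to the right of the start of the stationary geodesic to $\pt{C,t}$, then (\ref{cross}) gives $\bar L_t(y,C)\ge\bar L_t(y,y')-\OO(1)$. So for a large fixed $R$ and small $e(t)$, (\ref{jensen}) gives $\PP[X\ge-10R]\le1/2$, and hence $\E\max(X,-10R)\le-4R$.

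A path from distance $iR$ contains $i$ disjoint crossings of this kind. By (BK) it is dominated by a random walk with drift $\le-4R$ and bounded moments. The same applies on the left, so $\E\max_y(\bar L_t(y,0)+3|y|)\le C$. Applying this to the stationary solutions of slopes $\rho\pm2\theta$ gives $t\bar H(\pm2\theta)\le C$. In the original units we have shown that $t\mu(I_{3\theta/2})\le C\theta^{-2}$ for $t=T/C$, which proves the lemma.
\end{proof}

Thus $\mu$ is locally a doubling measure. It is not zero, so it has full support and no atoms, and for some $\beta>0$
\begin{equation}\label{dbl}
c(\theta/\theta')^{1/\beta}\le\mu(I_\theta)/\mu(I_{\theta'})\le C(\theta/\theta')^\beta,\qquad\theta\le\theta'.
\end{equation}
By (\ref{leg}), $\Gamma$ is differentiable and strictly concave.

\subsection{Estimates on the natural scale}\label{s5}

For large $t$ define $\sigma_t$ and $\ell_t$ by
$$\ell_t=\sigma_t^2=t\mu(I_{1/\sigma_t}),$$
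and put them equal to $1$ for small $t$. By (\ref{dbl}) there is a $\gamma\in(0,1/4)$ with
\begin{equation}\label{scale}
c(t/s)^{2\gamma}\le\ell_t/\ell_s\le C(t/s)^{1-2\gamma},\qquad s\le t.
\end{equation}
In \emph{$t$-units} we measure time in units of $t$, the coordinate $y$ in units of $\ell_t$, and weights in units of $\sigma_t$. The displacement of a path in $y$ is denoted by $\Delta y$.

\begin{lemma}\label{nat}
The following holds in $t$-units.

a) For fixed $A$, the maximum of $\bar W+A|\Delta y|$ over the paths in the rows $[0,t]$ that start or end in $|y|\le1$ is $\OO(1)$.

b) $\bar L_t(0,0)=\OO(1)$. For $1\le A\le t^c$, the H\"older norm of order $1/3$ of $\bar L_t$ on $[-A,A]^2$ is $\OO(A^C)$.
\end{lemma}

\begin{proof}
Consider the stationary solutions with slopes $\rho\pm(A+1)/\sigma_t$. By lemmas \ref{upper} and \ref{exit} and (\ref{scale}), their increments differ from their means by $\OO(|\Delta y|^{1/2}+|\Delta j|^\gamma)$. They bound the weights of paths, and a) follows by chaining and reflection.

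The characteristics of slope $\rho\pm M/\sigma_t$ move by $X\ge cM^\beta$ in time $t$. By (\ref{dbl}), the scale $\ell_t$ for these slopes is at most $CM^{-\beta}X$. So if $M\ge CA^{1/\beta}$, then except with probability $O(M^{-p})$ their geodesics to $[-A,A]$ start to the right, respectively to the left, of $[-A,A]$. In that case (\ref{cross}) places the increments of $\bar L_t(y,\cdot)$ between those of the two solutions. We use this for $M\le c\sigma_t$, and the trivial bound $L=\OO(t)$ on the remaining event. The increments are therefore $\OO(A^C|\Delta y|^{1/2})$, and by reflection the same holds in the first variable. Kolmogorov's criterion gives the H\"older bound. Finally $Z$ and $\bar L_t(Z,0)$ are $\OO(1)$.
\end{proof}

It follows that the geodesic between two given points at bounded distance has displacement $\OO(1)$ throughout. Applying a) in $\tau t$-units, we also see that, except with probability $O(\tau^p)$,
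\begin{equation}\label{thin}
\bar W\le\tau^{\gamma/2}-\tau^{-\gamma/2}|\Delta y|
\end{equation}
for all paths in the rows $[0,t]$ of duration $\le\tau$ that start or end in $|y|\le1/\tau$.

\begin{lemma}\label{bar}
The following holds in $t$-units, for large $t$.

a) With probability $\ge c(A,K,\eps)$, every path of duration $\ge\eps$ in $[-A,A]\times[0,1]$ has weight $\le-K$.

b) For $|y|\le1$, each of the events $\pm\bar L_t(0,y)\ge1$ has probability $\ge c$.
\end{lemma}

\begin{proof}
By (\ref{jensen}) and lemma \ref{nat}b, (\ref{low}) holds with a fixed $\delta$ in $s$-units, for all large $s$. Impose it in every slab of duration $\tau$, and impose (\ref{thin}). By (H) this has positive probability. A path of duration $\ge\eps$ then has weight at most $2-c(\eps/\tau-2)\sqrt\tau$. This proves a), and the lower tail in b).

Let $M_i$ be the maximum of $\bar L_t$ on $[0,1]\times[i,i+1]$. We claim that $\max_i\PP[M_i\ge\delta]\ge\delta$ for some $\delta>0$ and all large $t$. Otherwise $\max_iM_i^+\to0$ in probability along a sequence. By a) and (P), $\PP[|M_i|\le\delta]\le C_i\delta$. Together with lemma \ref{nat}a this gives, for a large fixed $\lambda$ and far along the sequence,
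$$\sum_i\E\exp(\lambda\min(M_i,1/\lambda))\le1/2.$$
Summing over the unit intervals visited at the times $t,2t,\dots$, we get, for fixed $N$,
$$\PP[\bar L_{Nt}(0,0)\ge-C\sqrt N]\le2^{-N}e^{C\lambda\sqrt N}+o(1).$$
For large $N$ this contradicts lemma \ref{nat}b and (\ref{scale}).

By the H\"older bound there is therefore, for each large $s$, a bounded $y$ with $\PP[\bar L_s(0,y)\ge\delta/2]\ge c$ in $s$-units. Take $s=\tau t$ and concatenate $\ell_t/\ell_s$ such steps. In $t$-units this takes a short time, has bounded displacement, and gains $\delta\sigma_t/2\sigma_s$, which is large when $\tau$ is small. We complete the path by lemma \ref{nat}b.
\end{proof}

\subsection{The surroundings of a branch point}\label{s6}

Fix $x<x'$ and $n$. Let $f=\bar h$ be the centered flat solution, and let $g,g'$ now be centered too. A site $z$ is a \emph{$b$-fork} if the best path to $x$ that goes up from $z$ and the best path to $x'$ that goes right from $z$ both have loss $\le b$, and the latter leaves the row at a site $u$ with $D(u)>D(z)$. The branch point $\mathsf b$ of the two geodesics is a $0$-fork.

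A box $Q$ of level $k$ is a translate of $[0,A)\times(0,1]$ in $2^k$-units, and we use these units and coordinates when we discuss $Q$. Given $\eps$, put $a=\eps A/10$, and let $Q^\circ$ be the part of $Q$ with $a\le y\le A-a$. A site is \emph{central} if it lies in $[10a,A-10a]\times[\eps,1-\eps]$.

We may add constants to $f$, $g$ and $g'$. The \emph{value} of a path that starts on row $0$, or ends at $x$ or $x'$, is its weight plus the corresponding constants. Call $Q$ \emph{good} if, for some choice of the constants, the following holds.
\begin{itemize}
\item[(G1)] For paths from row $0$ to $x$ or $x'$, the part before the first visit to $Q$ and the part after the last visit have value $\le K$. Paths that miss $Q$ have value $\le K$.
\item[(G2)] $f(y_0),g(y_L),g'(y_R)\ge-K$ for some $y_0\in[2a,A-2a]$ on the bottom row, and some $y_L\in[2a,4a]$, $y_R\in[A-4a,A-2a]$ on the top row.
\item[(G3)] On the top row, $D(5a)\le0<D(A-5a)$.
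\item[(G4)] Let $\mathcal D$ be the event that all paths between sites of $Q$ that avoid $Q^\circ$ have weight $\le K$. Given the weights outside $Q$, it has probability $\ge1/K$.
\end{itemize}
Goodness depends only on the weights outside $Q$, and so does $\Delta_Q=D(A-5a)-D(5a)$.

A solution is \emph{$t$-straight} at $z$ if its geodesics from all sites within distance $t^{1/2}$ of $z$ reach the row $t$ steps below $z$ within $t^{1-\gamma}$ of the characteristic through $z$. For backward solutions we use the row $t$ steps above.

\begin{lemma}\label{reg}
There is a $\gamma_1>0$ such that, given $\eps$ and $p$, the following holds for suitable large $A$ and $K$. Let $t$ be large, $N=\frac12\gamma_1\log_2t$, and let $Q_k\ni z$ be boxes of levels $k\le N$. There is an event $\mathcal G_t(z)$ of probability $\ge1-t^{-p}$, determined by the weights within distance $Ct$ of $z$, on which:

a) Every $t$-straight solution is $s$-straight for $t^{1/4}\le s\le t^{1/2}$.

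b) If $f,g,g'$ are $t$-straight, then all but $\eps N$ levels have the following property. If $z$ is a $\sigma_{2^k}$-fork and is central in $Q_k$, then $Q_k$ is good, with $f(z)=g(z)=g'(z)=0$. Moreover $f\le K$ on $Q_k$, and from $z$ up to the top row the two paths of the fork stay in $[5a,A-5a]$.
\end{lemma}

\begin{proof}
Let $h^\pm$ be the stationary solutions with directions $\xi\mp2t^{-\gamma}$. By (\ref{dbl}) their slopes are within $t^{-\gamma_1}$ of $\rho$, for some $0<\gamma_1<1/4$. By lemma \ref{exit} and (\ref{scale}), w.o.p. their geodesics from near $z$ end on the two sides of the window in the definition of straightness. Hence, near $z$, the geodesics and the horizontal increments of every $t$-straight solution lie between those of $h^-$ and $h^+$. Lemma \ref{exit} at depth $s$ gives a).

For b), put the origin at $z$ and use $2^k$-units. By the comparison with $h^\pm$, all geodesics that occur below stay within $t^{\gamma_1}$ lattice steps of $z$, and the bounds are needed only there. By lemma \ref{upper}b, for all but $\eps N/3$ levels,
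\begin{equation}\label{row}
|f(y)|,|g(y)|,|g'(y)|\le K_1(1+|y|)^{2/3}\quad\text{on the row of }z.
\end{equation}
Consider the two slabs at distance between $2^{i-1}$ and $2^i$ from this row. Let $\zeta_i$ be the least number such that, in $2^i$-units, each path in them from or to $y$ has weight at most $\zeta_i(1+|y|)^{1/4}-|\Delta y|$, and the passage time straight across at $y$ is at least $-\zeta_i(1+|y|)^{1/4}$. The $\zeta_i$ are independent and $\OO(1)$. The number of levels $k$ with $\zeta_i>K_12^{\gamma(k-i)/4}$ for some $i\le k$ is at most $\sum_i\lceil C\log^+(\zeta_i/K_1)\rceil$. Every exponential moment of a term tends to one as $K_1\to\infty$, so this number is below $\eps N/3$ with the required probability. At the other levels we sum over $i\le k$, using (\ref{scale}). The same two bounds then hold in $2^k$-units for the whole slab up to distance $2^k$, with a constant $K_2$ and with $|\Delta y|/2$ in place of $|\Delta y|$.

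The lower bound and (\ref{row}) give $f\le K_3(1+|y|)^{2/3}$ on the row $2^k$ below $z$. The upper bound propagates this to all rows within distance $2^k$. The same holds for $g$ and $g'$. Consequently a geodesic of $f$, $g$ or $g'$ that starts on the row of $z$ at $|y|\le A$ moves by at most $K_4A^{2/3}$ in these rows, and the solution is $\ge-K_4A^{2/3}$ along it. This also applies to the two paths of the fork. Choose $A$ with $K_4A^{2/3}\le a$, and then $K$ large. This gives (G1), (G2) and the last assertion of b). Condition (G3) follows from the monotonicity of $D$ along the paths of the fork.

The event $\mathcal D_k$ in (G4) occurs at all these levels. The event that $\mathcal D_k$ occurs although its conditional probability is $<1/K$ has probability $\le1/K$ given the outside of $Q_k$, and it is determined by the outside of $Q_k^\circ$. If $z$ is central in $Q_k$, then $Q_{k'}\subset Q_k^\circ$ for $k'\le k-k_0(\eps)$. We condition successively in each residue class modulo $k_0$. For large $K$, (G4) fails at no more than $\eps N/3$ of these levels, with the required probability.

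The conclusions that we have drawn about straight solutions, and (G4), involve only the weights within distance $Ct$ of $z$. We let $\mathcal G_t(z)$ be the event that they hold for all solutions in that region.
\end{proof}

The next lemma shows that good boxes are rare, and that any two of them can be filled so as to look the same near the branch point.

\begin{lemma}\label{plant}
Fix $\eps,A,K$, with $a$ large, and consider a sufficiently high level.

a) For every tiling by boxes, $\sum_Q\PP[Q\text{ is good}]\le C$.

b) Let $0<\delta<1$. Take two good boxes with $\Delta_Q\ge2\delta$, each with its own outside weights and its own pair $x,x'$, and identify them by a translation. Their weights can be coupled so that they agree on a fixed range of rows, the core, and so that the following holds on an event $\mathcal E$ of probability $\ge c(\delta)$. The two branch points coincide, and lie in a fixed region $Q^*$ at positive distance from the ends of the core and the sides of $Q^\circ$. Furthermore:
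\begin{itemize}
\item[$(*)$] Paths to $x$ with loss $\le\delta/4$ cross from the bottom to the top inside $Q$. Their restrictions to the core, with the least loss for each restriction, are the same in the two environments. The same holds for $x'$.
\end{itemize}
If a given box $q$ of small relative height $\tau$ that meets $Q^*$ is resampled, in the same way in both environments, then $(*)$ persists on $\mathcal E$ except with probability $O(\tau^p)$.
\end{lemma}

\begin{proof}
In b), change the constant in $g'$ so that $D(5a)\le-\delta$ and $D(A-5a)\ge\delta$. In a), take $\delta=1$ and make no change. Replace $y_0$ by a maximizer of $f(y)-3K|y-y_0|$ on the bottom side. This moves it by at most $1$, and now $f(y)\le f(y_0)+3K|y-y_0|$. Do the same for $y_L$ and $y_R$. We fill $Q$ from a fresh environment, in which we build a skeleton shaped like a Y.

Cut the time intervals $[0,1/3]$ and $[2/3,1]$ into slabs of small duration $s$, and place nodes on the dividing rows. The trunk goes linearly from $y_0$ to $(A/2,1/3-s)$, and then to $(A/2,1/3)$. From there the two arms go in one step to $(A/2\mp1,2/3)$, then to $(A/2\mp1,2/3+s)$, and then linearly to $y_L$ and $y_R$. The skeleton is the union of the geodesics between consecutive nodes. In b), the two fresh environments agree for times in $[1/3-s,2/3+s]$ and are otherwise independent. The core is $[1/3-s/4,2/3+s/4]$.

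By lemmas \ref{nat} and \ref{bar}b, each thin piece can be given a weight of prescribed sign and of the natural order for its duration, and a displacement of the natural order, with probability bounded below. The two arms can be treated together, since their pieces stay in disjoint strips with high probability. One such weight is small, while $1/s$ of them add up to a large amount. Choosing the signs successively, we obtain an event of probability $c>0$ with these properties. The skeleton is in $Q^\circ$ and away from its sides. The arms are at distance $\ge1$ after time $2/3$. The value of the left route to $x$ and the value of the right route to $x'$ are both within $\delta/100$ of $5K$.

Choose $C_1$ large, then $\eps_1$ small and then $\eps_2<s/10$ small. By lemma \ref{nat} and (\ref{thin}) we keep half of this probability when we also require:
\begin{itemize}
\item[(i)] All paths of the fresh slab that start in $Q$ have weight $\le C_1$.
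\item[(ii)] Moving the endpoints of a piece by $2\eps_1$ raises its passage time by at most $s\delta/100$.
\item[(iii)] Paths in $Q$ of duration $\le\eps_2$ with $|\Delta y|\ge\eps_1$ have weight $\le-K'$, where $K'=20(C_1+K)$.
\end{itemize}
For a given skeleton with given weights, all these requirements are decreasing in the other weights. By (H), lemma \ref{bar}a and (G4), we keep a positive probability when we add $\mathcal D$ and
\begin{itemize}
\item[(iv)] Paths in $Q$ of duration $\ge\eps_2$ that avoid the skeleton have weight $\le-K'$.
\end{itemize}
In b) we do this in both environments at once. This defines $\mathcal E$.

Call a path competitive if its value is $\ge5K-2$. A path that misses $Q^\circ$ has value $\le3K$. Each passage between $Q^\circ$ and a lateral side of $Q$ costs $K'$, by (iii) and (iv), while the pieces between such passages are bounded by (i), $\mathcal D$ and (G1). So a competitive path crosses from the bottom to the top inside $Q$, and it contains no subpath as in (iii) or (iv). Hence it touches the skeleton in every time interval of length $\eps_2$, and stays within $2\eps_1$ of one route. By (ii), its value exceeds that of the route by at most $\delta/20$.

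Such a path touches the last piece of the trunk both before and after the midpoint $\mathsf b_0$ of that piece, and does so below the core. If it is a geodesic up to the core, it passes through $\mathsf b_0$ by uniqueness. In the same way, if it is a geodesic above the core, it passes through the midpoint $\mathsf b_L$ or $\mathsf b_R$ of the first thin piece of its arm.

On $\mathcal E$, therefore, the bottom row is not $1$-split, in the units of the box. The top row is $1$-split, by (G3), and the geodesic to $x$ crosses inside $Q$. These three things happen together for at most one box of a tiling. This proves a).

In b), a path to $x$ with loss $\le\delta/2$ must take the left route, since $g\le g'-\delta$ at the end of the right one. A path to $x'$ with such a loss must take the right route. At the sites where these paths enter and leave the core, $f$, $g$ and $g'$ are thus equal, up to three constants, to passage times inside $Q$ from $\mathsf b_0$, to $\mathsf b_L$ and to $\mathsf b_R$. These passage times, and hence the sets of such sites, are the same in the two environments. This gives $(*)$. The branch point lies between the times $1/3-\eps_2$ and $2/3$.

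Finally resample $q$. By (\ref{thin}) and lemma \ref{nat}b, except with probability $O(\tau^p)$, the fresh passage times across the core are within $\delta/100$ of those obtained by leaving out the slab of $q$. This holds both before and after the resampling, and (i) remains true with $3C_1$. The margins $Q\setminus Q^\circ$ are untouched, so competitive paths still stay in $Q$. Paths with loss $\le\delta/4$ enter and leave the core at sites that had loss $\le\delta/2$ before. Hence $(*)$ persists.
\end{proof}

\subsection{Proof of theorem \ref{thm2}}\label{s7}

Lemmas \ref{upper} and \ref{lower} give $V(d)\asymp d$ and tightness. Let $d\to\infty$ and $n=d^{7/\gamma_1}$. Take any probability distribution on the pairs $0\le x<x'\le Cd$ with $x'-x\ge d^{1-\gamma}$. We will show that there are bounded numbers $u=u(d)$ such that
\begin{equation}\label{const}
\text{average of }\big|\QQ_{xx'}[\psi]-u\,\E\psi(h(\cdot,n))\big|\to0.
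\end{equation}
Here $\psi$ is any function of the coordinates in $[0,Cd]$ that is bounded by $1$ and has Lipschitz constant $d^{-1/2}$ in the supremum norm.

\emph{Step 1: which sites contribute.} In the term of $\QQ$ at $z=(k,j)$, delete column $k+1$ from the rows $\le j$ and close the gap. From now on $h$ is the flat solution in the resulting i.i.d. environment. The deleted column is regarded as an independent extra column, and the old solution is called $h^+$. Then $h^{z,s}(x)$ is a maximum over ordinary paths with corrected weights. The correction is $0$ for paths that pass on the left of $z$, and $s_1$ or $s_2$ for paths that go up or right from $z$. For paths that pass on the right it is $-\rho$ plus a nonnegative gain from the extra column. So a contributing site is a $(2|\iota|+\rho)$-fork, and it contributes an area at most $\min(\iota^2,|\iota|(D(u)-D(z)))$.

Let $r=d^{\eps_0}$ with $\eps_0$ small. Sites with $|k|>Cn$ have exponentially small contributions and $\iota=\OO(1)$, so we may discard events that are negligible w.o.p. in $d$. By lemma \ref{nat}, flat solutions are w.o.p. $j$-straight at height $j\ge r$. By lemma \ref{reg}a their geodesics have no vertical run of length $r$. We may therefore let paths use at most $r$ sites of the extra column, and cap its weights at $r$. All corrections are then $O(r^2)$.

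By lemma \ref{nat}, a contributing site is w.o.p. within $r^3\ell_{n-j}$ of the characteristics through both $(x,n)$ and $(x',n)$. By (\ref{scale}) this forces $n-j\ge d$, and $g,g'$ are $(n-j)$-straight at the site.

The rows $j\le d$ are negligible. Indeed, w.o.p. the paths of such a fork reach row $d+1$ within $d^2$ steps, so these rows contribute at most $d^5$ times the oscillation of $D$ on row $d+1$ within $n^{1-\gamma}$ of the characteristic. By (\ref{cross}), $D$ lies there between the increments of $h^-$ and $h^+$ over $[x,x']$, where for this comparison $h^\pm$ are the stationary solutions from the proof of lemma \ref{reg} with $t=n$. The oscillation thus has mean $O(dn^{-\gamma_1})=O(d^{-6})$. The same comparison shows that the flat and the stationary increments on row $n$ differ by $o(1)$ on $[0,Cd]$.

At all remaining sites the four solutions $h,h^+,g,g'$ are w.o.p. $\sqrt d$-straight. The same is true at $\mathsf b$, which exists and lies above row $n/2$ with probability tending to one. To see the latter, note that by lemma \ref{bar}a and (BK) the number of disjoint paths of bounded weight across a box, in $n$-units, is tight. So the geodesics from an interval of length $\ell_n$ in row $n$ form a tight number of classes at row $n/2$. Since $d/\ell_n\to0$, translation invariance gives the claim.

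\emph{Step 2: large $\iota$.} We show that the part of $\QQ_{xx'}$ with $|\iota|>M$ has small mass when $M$ is large. Consider the scales $t=d^{1/2},d^{1/4},\dots$. Apply lemma \ref{reg} with $\eps=1/10$, using boxes from a bounded number of tilings in which $z$ is central. Say that scale $t$ fails at $z$ if $\mathcal G_t$ fails, with or without the extra column, or if the last $t$ weights of that column sum to more than $t^2$.

Let $t$ be the largest scale that fails. At all scales $\ge t$ the four solutions are straight. The geodesic of $h^+$ then leaves the extra column within $t$ steps, so $|\iota|\le t^4$. For the same reason, $|\iota|>M$ forces a failure at some $t\ge M^{1/8}$.

Let $t'=t^{C_0}$ be a larger scale, with $C_0$ depending only on $\gamma$ and $\gamma_1$. If $t'\le\sqrt d$, lemma \ref{reg}b gives a level $k\le C\log t$ with $\sigma_{2^k}\ge t^5$ at which $Q_k$ is good. The failure at scale $t$ is determined by the extra column and the weights inside $Q_k$, so it is independent of the goodness of $Q_k$. By lemma \ref{plant}a these sites contribute at most
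$$Ct^8\sum_k\sum_Q\PP[Q\text{ is good}]\,|Q|\,t^{-p}\le C_pt^{C-p}.$$
If $t'>\sqrt d$ the same bound follows by summing over all sites. The exponent $C$ does not depend on $p$, so the sum over $t\ge M^{1/8}$ tends to zero as $M\to\infty$.

\emph{Step 3: a mark at the branch point.} Let $|\iota|\le M$, with $M\ge\rho$, and suppose that the indicator in $\QQ$ equals one. Raise the weight at $z$ by $3M$, the weight above it by $M+s_1$, and the weight to its right by $M+s_2$. Relative to the corrected weights, paths through $z$ gain $4M$ and the others at most $3M$. So $z$ becomes the branch point. Make this change of variables, and integrate over $s$ and the extra column. By (F), this part of $\QQ_{xx'}[\psi]$ equals
$$\E[\mathfrak s\,\psi(h(\cdot,n))]+o(1),\qquad0\le\mathfrak s\le C_M.$$
The mark $\mathfrak s$ is determined by the weights within distance $Cr$ of the places where paths with loss $\le r^3$ meet the column of $\mathsf b$, together with the losses and the shapes of the paths at these places.

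\emph{Step 4: the mark forgets the large scales.} Fix a small $\eps$. Take $A,K,N$ from lemma \ref{reg} with $t=\sqrt d$, and with $p$ so large that $\mathcal G_t(z)$ holds at all relevant sites. Use the levels $(1-\gamma/2)N\le k\le N$. We take $\eps_0$ so small that $r^3=o(\sigma_{2^k})$. Round the widths of the boxes to powers of two, and their slope to a multiple of $2^{-(1-\gamma/2)N}$. The second rounding moves the sides by $o(\ell_{2^k})$. We then have nested tilings by lattice translates, which we shift uniformly at random. Let $Q_k$ be the box that contains $\mathsf b$. On average over $k$, with probability $\ge1-C\eps$ the point $\mathsf b$ is central in $Q_k$ and the conclusions of lemma \ref{reg}b hold.

In this situation $\Delta_{Q_k}$ is rarely small. For a given $Q$, let $S$ be its top part of height $\eps$. Condition on the geodesic $\pi$ to $x$ and on all weights outside $S\setminus\pi$. The remaining weights are conditioned on a convex decreasing event. Let $X$ be the least loss of a path to $x$ that crosses $S$ inside $Q$ without meeting $\pi$. Suppose that $Q$ is good, and that the maximum of $f$ on the bottom of $S$ and the maximum of $g$ on the top add up to at most $2K$ more than the value of $\pi$. By (H) and lemma \ref{bar}a, $X\ge1$ has conditional probability $\ge c$. By (P), $X\ge2\delta$ then has conditional probability $\ge c^{2\delta}$. In the situation above, the geodesic to $x'$ shows that $X\le\Delta_Q$. By lemma \ref{plant}a, this situation occurs together with $\Delta_{Q_k}<2\delta$ with probability at most $C(1-c^{2\delta})$. Fix $\delta$ so that this is $\le\eps$.

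Let $\mathcal F_k$ be generated by the pair, the tilings, $Q_k$ and the weights outside $Q_k$. These $\sigma$-fields decrease in $k$, so $u_k=\E[\mathfrak s|\mathcal F_k]$ is a bounded reverse martingale. For each fixed $m$ we can therefore choose $k=k(d)$ such that $\E|u_{k-m}-u_k|\to0$, while $Q_k$ is good with $\Delta_{Q_k}\ge2\delta$ with probability $\ge1-C\eps$.

Take two such configurations $\omega_1,\omega_2$ of $\mathcal F_k$, and couple their boxes by lemma \ref{plant}b, with $\tau=2^{-m}$. Let $q$ be a box of level $k-m$ that meets $Q^*$. Under $(*)$ the pair $(1_{\mathsf b\in q},\mathfrak s1_{\mathsf b\in q})$ is the same in both environments, because a column through $q$ meets $Q$ only well inside the core. Let $e_q$ be the conditional probability that the two pairs differ, given the weights outside $q$. Then $\E[e_q;\mathcal E]=O(\tau^p)$. Let $u_q^1,u_q^2$ be the conditional means of $\mathfrak s$ given these weights and $\mathsf b\in q$. These are the values of $u_{k-m}$ when $\mathsf b\in q$, and
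$$\PP[\mathsf b\in q\mid\text{outside }q]\,|u^1_q-u^2_q|\le2C_Me_q.$$
Distinguish whether $e_q\le\tau^{p/2}$, and sum over the at most $C\tau^{-2}$ boxes $q$. This gives
$$c(\delta)\,|u_k(\omega_1)-u_k(\omega_2)|\le\sum_{i=1,2}\E\big[|u_{k-m}-u_k|\,\big|\,\omega_i\big]+O(\tau).$$
Choose $m$ large. Then $u_k$ is within $\eps$ of a constant with probability $\ge1-C\eps$. The total weight in $Q_k$ is $o(\sqrt d)$, so $\psi(h(\cdot,n))$ is within $o(1)$ of an $\mathcal F_k$-measurable variable. Letting $d\to\infty$, then $\eps\to0$ and then $M\to\infty$ proves (\ref{const}).

\emph{Step 5: Stein's equation.} Let $0=y_0<\dots<y_m$, let $B_l$ be the increment of $d^{-1/2}B$ over $[dy_{l-1},dy_l]$, and take $\Psi=\psi(B_1,\dots,B_m)$ with $\psi$ smooth and compactly supported. Sum lemma \ref{ident} over $dy_{l-1}<x<dy_l$ and divide by $\sqrt d$. The left side is $\E[B_l\psi]+O(d^{-1/2})$. By (\ref{convex}), the pairs at distance below $d^{1-\gamma}$ contribute $O(d^{-\gamma})$. By (\ref{const}),
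$$\E[B_l\psi]=2u(y_l-y_{l-1})\E[\partial_l\psi]+o(1).$$
So in every subsequential limit the $B_l$ are independent centered Gaussian variables, with variances proportional to $y_l-y_{l-1}$. By step 1 the same holds for the stationary solution. \qed

\subsection{Proof of theorem \ref{thm1}}\label{s8}

Let $\rho=\Gamma'(\xi)$. By lemma \ref{nat} we can pass to a subsequence along which $\bar L_{\tau n}$, in $n$-units, converges to a continuous kernel $\LL_\tau$ for all rational $0<\tau\le1$. We may also assume that
$$V(\ell_n)/\ell_n\to v>0,\qquad n\sigma_n^{-1}\bar H(\theta/\sigma_n)\to\HH(\theta),\qquad\sigma_{\tau n}/\sigma_n\to\eta(\tau)\le C\tau^\gamma.$$
Put $\kappa=1/50$, $\eta=\eta(\tau)$ and $r=\eta^{2-\kappa}$. The limit has the following properties.
\begin{itemize}
\item[(L1)] It is translation invariant, and $\LL_{\tau+\tau'}$ is the max-plus product of independent copies of $\LL_\tau$ and $\LL_{\tau'}$.
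\item[(L2)] $\LL_\tau$ satisfies the bounds of lemma \ref{nat}, in the units $\eta^2$ and $\eta$.
\item[(L3)] The restrictions of $\LL_\tau$ to $y,y'\le0$ and to $y,y'\ge r$ are independent, up to an error $O(\eta^p)$ in total variation.
\item[(L4)] Let $g$ be an independent two-sided Brownian motion with variance $v$ and drift $\theta$, and put $g^*(y)=\max_{y'}(\LL_\tau(y,y')+g(y'))$. Then $g^*$ has the same increments in law as $g$, and $\E[g^*(0)-g(0)]=\tau\HH(-\theta)$.
\end{itemize}
For (L3), the geodesics in question lie on the two sides of $y=r/2$ as soon as those from $0$ to $0$ and from $r$ to $r$ do. Property (L4) is theorem \ref{thm2} for the slope $\rho-\theta/\sigma_n$, after a reflection. The variance does not depend on $\theta$, since solutions of different slopes differ by a monotone function. By (L2), w.o.p. in $1/\eta$ the maximum defining $g^*(y)$ is attained within $r$ of $y$.

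\emph{The function $\HH$ is quadratic.} Restrict the maximum in (L4) to $|y'|\le r$, and expand the Cameron-Martin density in $\theta$. This shows that $\tau\HH$ is a polynomial of degree $<m$, up to an error $O(r^{m/2})$. For large $m$ the error is $o(\tau)$ as $\tau\to0$, so $\HH$ is a polynomial.

Let $Z^\theta$ be the maximizer in $g^*(0)$ for $\tau=1$. Then $\HH''(0)$ is the derivative of $\E Z^\theta$ at $0$. For $\theta>0$ the maximizer decreases if we keep the drift only on $[0,1]$. Its mean then becomes $\E\phi(\chi+\theta)$, where $\chi$ is the Gaussian increment over $[0,1]$, and $\phi$ is nondecreasing and not constant. Hence $\HH''(0)\ge\E[\chi\phi(\chi)]/v>0$, for every subsequential limit. If $\HH$ had degree $q>2$, then replacing $n$ by $\tau n$ and letting $\tau\to0$ slowly would give a limit with $\HH=c\theta^q$, which is impossible. By the definition of $\sigma_n$, $\HH'(1)-\HH'(-1)=1$. Thus $\HH(\theta)=\theta^2/4$.

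It follows that $\sigma_n$ is regularly varying with index $1/3$. By theorem \ref{thm2}, $V$ is regularly varying with index $1$. Put
\begin{equation}\label{ab}
a_n=(V(\ell_n)/2\ell_n)^{2/3}\sigma_n,\qquad b_n=(V(\ell_n)/2\ell_n)^{1/3}\ell_n.
\end{equation}
In these units $v=2$, $\HH(\theta)=\theta^2/4$ and $\eta=\tau^{1/3}$. For exponential weights the limit is the directed landscape $\LL^0$, \cite{DV}, so $\LL^0$ also satisfies (L1)--(L4). We compare $\LL$ with $\LL^0$. Put $\delta=\eta^{2-4\kappa}$.

\begin{lemma}\label{burke}
Let $g$ be Brownian motion with $g(0)=0$, and let $l\ge\delta$. The joint law of $g^*|_{[\delta,l]}$ and $g(l+\delta)$ is the same for $\LL_\tau$ and $\LL^0_\tau$, up to $O(\eta^p)$ in total variation.
\end{lemma}

\begin{proof}
Let $U=g^*(\delta)$ and $U'=g(l+\delta)-g^*(l)$, and let $\mathcal W$ be the increments of $g^*$ on $[\delta,l]$. All identities below hold up to $O(\eta^p)$. The variables $X=-g^*(-\delta)$ and $X'=g^*(l+2\delta)-g(l+\delta)$ are independent of each other and of $(U,\mathcal W,U')$, by (L3). By (L4), $X+U$, $\mathcal W$ and $U'+X'$ are independent. Induction on $i+j$ gives
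$$\E[U^iU'^j|\mathcal W]=\E U^i\,\E U'^j\quad\text{in }L^1.$$
Take $l=2\delta$. Since $g(3\delta)$ is the sum of $U$, an increment in $\mathcal W$, and $U'$, the cumulant of $U$ of order $i+1$ equals the joint cumulant of $U$ with $i$ copies of $g(3\delta)$. By the Cameron-Martin formula this is $2^i$ times the $i$th derivative at $\theta=0$ of the mean of $U$ under drift $\theta$. That mean is $\theta\delta+\tau\theta^2/4$. The error passes to the derivatives by interpolation, since all of them are bounded. So the moments of $U$ are the same in both models, and by subtraction so are those of $U'$.

Now $U$ and $U'$ are the sums of the Gaussian increments of $g$ over $[0,\delta-r]$ and $[l+r,l+\delta]$ and of remainders $\OO(\sqrt r)$. The two increments are independent of $\mathcal W$ and of the remainders. Expand their densities in the remainders to order $m$. The terms agree in the two models, and the error in $L^1$ is $O((r/\delta)^{m/2})$.
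\end{proof}

Let $g_s=\LL^0_s(\cdot,0)$. This is the top curve of a rescaled parabolic Airy line ensemble. Given the second curve $\tilde g$ and its own values outside an interval, it is a Brownian bridge conditioned to stay above $\tilde g$, \cite{CH}. We use the standard $e^{-cx^{3/2}}$ tail bounds for these curves on unit intervals, and \cite[Theorem 1.8]{Da}. That theorem states that, for $k\ge1$ and an interval of length $T\ge1$, the ensemble is obtained by conditioning another ensemble on non-intersection, an event of probability $\ge e^{-C_kT^3}$. In the other ensemble the top $k$ curves on the interval are independent Brownian bridges, given everything else.

Let $\chi$ be a bounded random variable with a bounded density, $\psi(a)=\PP[a+\chi\le0]$, and $\mathcal U_s(f)=\E\psi(\sup(f+g_s))$. Write $f\LL_\tau$ for the max-plus product.

\begin{lemma}\label{swap}
Uniformly for $f\le K$ and $s_0\le s\le1$, $\E\,\mathcal U_s(f\LL_\tau)=\mathcal U_{s+\tau}(f)+o(\tau)$.
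\end{lemma}

\begin{proof}
Write $g=g_s$ and absorb $\chi$ into $f$. We must show that $\PP[f+g^*\le0]$ is the same for $\LL_\tau$ and $\LL^0_\tau$ up to $o(\tau)$. By the parabolic decay of $g$ and (L2), we may set $f=-\infty$ outside $[-T+2,T-2]$, where $T=C\log^{1/3}(1/\tau)$. Put $\beta=\eta^{1-3\kappa}$. On $[-T,T]$, w.o.p., $|g^*-g|\le\beta/10$, and $g$ and $\tilde g$ oscillate by at most $\beta/10$ on intervals of length $4\delta$.

Consider first the event that $f+\tilde g\le-3\beta$ everywhere. Condition on $\chi$, $\tilde g$ and $g(\pm T)$. The probability becomes
\begin{equation}\label{gibbs}
\mathcal Z^{-1}\,\E\big[1\{f+g^*\le0\}\,1\{g>\tilde g\text{ on }[-T,T-1]\}\,q(g(T-1))\big],
\end{equation}
where $g$ is now a Brownian motion, $0\le q\le1$ accounts for the last unit interval, and $\mathcal Z$ is the normalization. By \cite{Da} with $k=1$, $\mathcal Z\ge\tau^C$ except with probability $\tau^2$.

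We explore from left to right on a grid of mesh $\delta$. Observe $g$ until the first grid point where $g-\tilde g>3\beta/2$, and skip one cell. Then observe $g^*$ until the first grid point where $g^*-\tilde g<3\beta/2$, skip one cell, and start again. We always return to $g$ just before $T-1$. Where $g^*$ is not observed, $f+g^*\le0$ holds automatically. Where $g$ is not observed, $g>\tilde g$ holds automatically. So the integrand in (\ref{gibbs}) is w.o.p. a function of the observations.

Each stretch on which $g^*$ is observed begins after a stopping time for $g$. By (L3) it uses a part of the kernel that is independent of the earlier observations. For each possible beginning and end, its law is given by lemma \ref{burke}. There are polynomially many possibilities, so the observations have the same law in both models up to $O(\eta^p)$. The same is then true of (\ref{gibbs}).

It remains to bound the probability that $f+g^*\le0$ and $\sup(f+\tilde g)>-3\beta$. In that case $|\sup(f+g)|\le3\beta$, which has probability $O(\beta)$ over $\chi$. In addition, there is a $y$ with
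$$f(y)+\tilde g(y)\ge\sup(f+g)-4\beta,$$
a condition that does not involve $\chi$. At this point $g-\tilde g\le4\beta$, and $f+\Sigma$ is within $4\beta$ of its supremum, where $\Sigma=(g+\tilde g)/2$.

Fix a unit interval that contains $y$. By \cite{Da} with $k=2$ we may, at the cost of a constant factor, take $g$ and $\tilde g$ to be independent bridges on the concentric interval of length $3$, restricted to non-intersection. Then $\Sigma$ and $g-\tilde g$ are independent given the endpoints. Divide the unit interval into blocks of length $\beta^{2-2\kappa}$. At the left end of the block that contains $y$, w.o.p. $g-\tilde g\le\beta^{1-2\kappa}$. By the reflection principle, a bridge does this at a given point, and stays positive, with probability $O(\beta^{3-6\kappa})$.

The expected number of blocks on which $f+\Sigma$ comes within $4\beta$ of its supremum over the unit interval is bounded. Indeed, add to $\Sigma$ a bump of height $5\beta$ on such a block, falling to zero on the two neighbours. This moves the supremum into these three blocks, and its Cameron-Martin energy is $O(\beta^{2\kappa})$. Altogether the probability is $O(T\beta^{4-6\kappa})=o(\eta^3)=o(\tau)$.
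\end{proof}

Let $f$ be finite at finitely many points and $-\infty$ elsewhere. Let $f_i$ be its product with $i$ independent copies of $\LL_\tau$. By lemma \ref{nat}a, $\sup_{i\le1/\tau}\sup f_i$ is tight, uniformly in $\tau$. Sum lemma \ref{swap} over $i$, stopping if $\sup f_i>K$. Letting $\tau\to0$ and then $K\to\infty$ gives
$$\E\,\mathcal U_{s_0}(f\LL_{1-s_0})=\mathcal U_1(f).$$
As $s_0\to0$, the functions $f\LL_{1-s_0}$ are bounded above and locally equicontinuous in probability. By (L2), their products with $\LL_{s_0}(\cdot,0)$ and with $\LL^0_{s_0}(\cdot,0)$ both differ by $o(1)$ from their value at $0$. Hence $\max_y(f(y)+\LL_1(y,0))$ and $\max_y(f(y)+\LL_1^0(y,0))$ have the same law for every such $f$. So $\LL_1(\cdot,0)$ has the finite-dimensional distributions of $\mathcal A(y)-y^2$, and by reflection so has $\LL_1(0,\cdot)$.

This holds for every subsequential limit, with the normalization (\ref{ab}). Lemma \ref{nat}b gives the tightness and the convergence of moments, and theorem \ref{thm1} is proved. \qed

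\end{document}
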